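# A Widder theorem for the porous medium equation in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all nonnegative solutions of $u_t=\Delta u^m$, $m>1$, on hyperbolic space and on every Cartan–Hadamard manifold of pinched negative curvature. No growth condition is imposed. A solution is determined by two measures, its initial trace and a lateral trace on the sphere at infinity. An explicit entropy inequality characterizes the pairs that occur and gives the existence time up to a constant factor. This answers Vázquez's question on the optimal uniqueness class. We also give a necessary and sufficient condition for solvability on an arbitrary manifold, and settle the uniqueness question of Muratori and Punzo for critical curvature.

## 1. Introduction and results

We study
$$u_t=\Delta u^m,\qquad m>1,$$
on a connected noncompact Riemannian manifold $M$ of dimension $N\ge2$. Fix $o\in M$ and put
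$$\rho=d(o,\cdot),\qquad \alpha=\frac1{m-1},\qquad p=\frac m{m-1}.$$
Thus $1/m+1/p=1$ and $p/m=p-1=\alpha$. Measures are nonnegative unless stated otherwise.

A *solution on $(0,T)$*, where $T\le\infty$, is a continuous nonnegative distributional solution on $M\times(0,T)$. It has *initial trace* $\mu$, a Radon measure, if $u^m\in L^1_{\rm loc}(M\times[0,T))$ and $u(t)\to\mu$ vaguely as $t\downarrow0$.

### Known results

On $\mathbb R^N$ the theory is complete. Every solution has an initial trace with $\sup_{R\ge1}R^{-N-2\alpha}\mu(B_R)<\infty$ (Aronson–Caffarelli [AC]). Every such measure occurs (Bénilan–Crandall–Pierre [BCP]), and it determines the solution (Dahlberg–Kenig [DK]). This is the analogue of Widder's theorem for the heat equation. A weighted Euclidean version is proved in [GMPS].

In negative curvature, to my knowledge, only special classes of solutions have been understood.

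* Grillo, Muratori and Punzo [GMP1] treat finite initial measures.
* The papers [GMP2, MP, GMP3] treat pointwise growth classes. On $\mathbb H^N$ they prove existence and uniqueness in the class $|u|^{m-1}\le C(1+\rho)$. As noted in [GMP3], these methods give no full analogue of the Euclidean integral condition.
* Vázquez [V2] found an explicit nonzero solution on $\mathbb H^N$ with zero initial trace. He posed the problem of finding the optimal uniqueness class for nonnegative solutions (item (vii) of his list of open problems).

### Entropy and boundary trace

Call $M$ *pinched* if it is complete and simply connected, with sectional curvatures in $[-b^2,-a^2]$ for some $a>0$. Let $\partial M$ be its sphere at infinity and $\overline M=M\cup\partial M$.

Write $\langle f\rangle_x$ for the mean of $f$ over $B(x,1)$, and $\langle f\rangle=\langle f\rangle_o$. Let $G$ be the Green function of $-\Delta$. A *potential* is a function $G\tau\not\equiv\infty$, with $\tau$ a measure on $M$. Set
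$$g(y)=\langle G(\cdot,y)\rangle,\qquad K_y=G(\cdot,y)/g(y).$$
The Martin kernel $K_y$ extends to $y\in\partial M$. For a measure $\sigma$ on $\overline M$, write $K\sigma=\int K_y\,d\sigma(y)$ and $\|\sigma\|=\sigma(\overline M)$.

Fix a maximal $1$-separated set $X\subset M$ containing $o$. The *shadow* of $z\in M$ is
$$O_z=\{y\in\overline M:\ d(z,[o,y])\le1\},$$
where $[o,y]$ is the geodesic segment or ray. Define the *entropy*
$$\mathcal E(\sigma)=\sum_{z\in X}g(z)^{1/p}\,\sigma(O_z)^{1/m}.$$
In the ball model of $\mathbb H^N$ we have $g(z)\asymp(1-|z|)^{N-1}$, and $O_z$ is essentially the Carleson box at $z$.

Call a measure $\pi$ on $\overline M$ *tame* if it is carried by an increasing union of Borel sets $E_k$ with $\mathcal E(\pi|_{E_k})<\infty$. For tame $\pi$, let $\ell(\pi)\in[0,\infty]$ be the infimum of those $l>0$ for which there is $C_0<\infty$ with
$$\|\sigma\|\le C_0+l\,\mathcal E(\sigma)\qquad\text{for all }\sigma\le\pi. \tag{1}$$
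If $\pi$ is not tame, put $\ell(\pi)=\infty$.

For $0\le f\in L^1_{\rm loc}(M)$, let $\operatorname{Tr}f$ be the smallest Borel measure on $\partial M$ that dominates every measure $\beta$ on $\partial M$ satisfying
$$\mathcal E(\beta)<\infty,\qquad K\beta\le f+P\ \text{ for some potential }P. \tag{2}$$

A *time cutoff* is a Lipschitz function $\eta$ with compact support in $[0,T)$. Given a solution $u$, put
$$w(t)=\int_0^tu^m\,ds,\qquad f_\eta=\int_0^T\eta\,u^m\,dt.$$

### New results

For a Radon measure $\mu$ on $M$ and a Borel measure $\nu$ on $\partial M\times[0,T)$, define measures on $\overline M$ by
$$\pi_t=g\mu+\nu(\,\cdot\times[0,t]).$$

**Theorem 1.** *Let $M$ be pinched. There is $C_*=C_*(N,m,a,b)$ such that the following hold.*

**(a)** *Every solution on $(0,T)$ has an initial trace $\mu$. There is also a unique Borel measure $\nu$ on $\partial M\times[0,T)$, the lateral trace, such that*
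$$\operatorname{Tr}f_\eta=\int\eta(t)\,\nu(\cdot,dt)\quad\text{for every time cutoff }\eta\ge0. \tag{3}$$

**(b)** *Two solutions on $(0,T)$ with the same pair $(\mu,\nu)$ coincide.*

**(c)** *The pair of a solution on $(0,T)$ satisfies $\ell(\pi_t)^m\le C_*/(T-t)$ for $0\le t<T$.*

**(d)** *Every pair with $\ell(\pi_t)^m\le1/(C_*t)$ for $0<t<T$ belongs to a solution on $(0,T)$.*

In particular, global solutions correspond bijectively to pairs with $\ell(\pi_t)=0$ for all $t$. Germs of solutions at $t=0$ correspond to germs of pairs with $\ell(\pi_t)<\infty$ for some $t>0$. Let $T(\mu)$ be the supremum of the existence times of solutions with initial trace $\mu$, or $0$ if there are none. Then
$$T(\mu)\asymp\ell(g\mu)^{-m}.$$

Two examples on $\mathbb H^N$ show how this differs from the Euclidean theory.

* No condition on the masses $\mu(B(o,R))$ characterizes initial traces. The volume measure is the trace of $u\equiv1$. Move it onto a single ray, preserving distance to $o$. The resulting measure $\mu$ has $\|g\mu\|=\infty$, whereas $\mathcal E(\sigma)\le C\|\sigma\|^{1/m}$ for measures on a ray. So $T(\mu)=0$.
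* If $F\subset\partial M$ has upper box dimension less than $N-1$, every finite measure on $F$ has finite entropy, by Hölder's inequality. So every finite measure on $F\times[0,\infty)$ is the lateral trace of exactly one global solution with $\mu=0$.

The next result needs no geometric hypothesis.

**Theorem 2.** *On any $M$, let $\lambda(\mu)$ be the infimum of those $\lambda>0$ for which*
$$-\Delta V+\lambda V^{1/m}\ge\mu \tag{4}$$
*has a distributional solution $0\le V\in L^1_{\rm loc}(M)$. Then*
$$\alpha\,\lambda(\mu)^{-m}\le T(\mu)\le p^m\lambda(\mu)^{-m}.$$

Theorem 1 describes all nonuniqueness. In terms of growth, it gives the following sharp answer to Vázquez's question.

**Theorem 3.** *Let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing.*

**(a)** *Suppose $\int^\infty dr/\omega=\infty$ and $M$ is pinched. A solution with $u^{m-1}\le C\omega(\rho)$ outside a ball, uniformly in time, has $\nu=0$. Such solutions are therefore determined by their initial traces.*

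**(b)** *Suppose $\int^\infty dr/\omega<\infty$. Then $\mathbb H^N$ carries a nonzero solution with $\mu=0$ and $u^{m-1}\le\omega(\rho)$.*

The last result answers the uniqueness question left open in [MP]. It was proved in [GMP3] under an additional, closely matching upper curvature bound. Here solutions may change sign, and $u^m=|u|^{m-1}u$.

**Theorem 4.** *Let $M$ be a Cartan–Hadamard manifold with radial Ricci curvature at least $-C(1+\rho^2)$. Very weak solutions of the Cauchy problem are unique in the class $|u|^{m-1}\le C\log(2+\rho)$.*

**Method and credit.** A time average of $u^m$ satisfies (4). We linearize around it and use Ancona's theory for the resulting Schrödinger operator. Marcus [Ma] used this strategy for the superlinear elliptic equation $\Delta v=v^q$, and Lemma 8(c) below is related to Ancona's fine regularity criteria [A2]. Working with potentials of solutions goes back to Pierre [P]. The entropy is modelled on Beurling–Carleson sums, as in [Ko, IN].

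## 2. Standard tools

For bounded measurable $c\ge0$, let $G^c$ be the minimal Green function of $-\Delta+c$. It exists if $c\not\equiv0$ or if $M$ is pinched. The terms $c$-harmonic, $c$-potential and so on refer to this operator. Inequalities between locally integrable functions hold almost everywhere.

By the Riesz decomposition, a nonnegative $c$-superharmonic function $V$ is the sum of $G^c((-\Delta+c)V)$ and a nonnegative $c$-harmonic function. We also use the following standard facts.

* **(P1)** A $c$-subharmonic function below a $c$-potential is nonpositive.
* **(P2)** A nonnegative $c$-superharmonic function below a $c$-potential is a $c$-potential. Every potential is a $c$-potential.
* **(P3)** A $c$-potential $Q=G^c\tau$ with $\int gcQ<\infty$ lies below a potential, namely $G\tau=Q+G(cQ)$.
* **(Kato)** If $f,\varphi\in L^1_{\rm loc}$ and $\Delta f\ge\varphi$, then $\Delta f_+\ge1_{\{f>0\}}\varphi$.

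We need two facts from the local theory of the equation [V1, DGV].

* On a smooth relatively compact domain, the Dirichlet problem with bounded nonnegative initial data and nonnegative $C^1$ boundary data for $u^m$ has a weak solution. It is bounded for bounded times and obeys the comparison principle.
* A family of locally bounded nonnegative weak solutions that is bounded in $L^m_{\rm loc}$ is locally uniformly bounded and equicontinuous in the interior.

For the sup bound, Moser iteration gives $\sup u\le C(1+\iint u^{m+1})^{1/2}$ on nested cylinders, and one power of $u$ is absorbed in the usual way. The Euclidean interior estimates apply in local coordinates with unit volume element.

## 3. Existence on an arbitrary manifold

If $u$ has initial trace $\mu$, integration in time gives
$$\Delta w(t)=u(t)-\mu,\qquad -\Delta f_\eta=\eta(0)\mu+\int\eta'u\,dt. \tag{5}$$

**Lemma 5.** *Let $0\le t<T'<T$. There is a time cutoff $\eta\ge1_{[0,t]}$ such that, for every solution on $(0,T)$ with initial trace $\mu$, the function $f_\eta$ satisfies (4) with $\lambda=p(T'-t)^{-1/m}$.*

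*Proof.* Take $\eta=1$ on $[0,t]$ and $\eta(s)=\big((T'-s)_+/(T'-t)\big)^p$ afterwards. Hölder's inequality gives
$$\int|\eta'|u\le f_\eta^{1/m}\Big(\int_t^{T'}|\eta'|^p\eta^{-\alpha}\Big)^{1/p}=\lambda f_\eta^{1/m}.$$
Now use (5). ∎

**Proposition 6.** *Let $V\in L^1_{\rm loc}$ have a positive lower bound, let $\Lambda_0>0$, and put $c=\Lambda_0V^{-1/p}$. Let $(H_t)_{t\in\mathbb R}$ be a nondecreasing right-continuous family of $c$-harmonic functions, zero for $t<0$. Assume*
$$G^c\mu+H_\infty\le V.$$
*Then there is a solution on $(0,\alpha\Lambda_0^{-m})$ with initial trace $\mu$ such that, for each time cutoff $\eta$,*
$$|f_\eta|\le C_\eta V,\qquad \Big|f_\eta-\int\eta\,dH_t\Big|\le C_\eta\,G^c(\mu+cV). \tag{6}$$

*Proof.* **Approximation.** Choose a smooth exhaustion $\Omega_j$ and functions $0\le\mu_j\in C_c(\Omega_j)$ with $\mu_j\to\mu$ vaguely and $G^c\mu_j\le G^c\mu$. To obtain them, restrict $\mu$ to a large compact set, apply the semigroup of $\Delta-c$ for a short time, and cut off.

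Let $H^j$ be the mollification of $H$ in time with a kernel supported in $(0,1/j)$. Let $u_j$ solve the equation in $\Omega_j$, with $u_j(0)=\mu_j$ and $u_j^m=\partial_tH^j$ on $\partial\Omega_j$. Then $w_j(t)=\int_0^tu_j^m$ satisfies
$$\Delta w_j=u_j-\mu_j\ \text{ in }\Omega_j,\qquad w_j=H^j_t\ \text{ on }\partial\Omega_j.$$
In particular, $w_j$ is continuous up to the boundary.

**A barrier.** For $\Lambda\ge\Lambda_0$, let $W=W_{j,\Lambda}$ solve
$$-\Delta W+\Lambda V^{-1/p}W=\mu_j\ \text{ in }\Omega_j,\qquad W=H_\infty\ \text{ on }\partial\Omega_j.$$
Then $W$ is continuous and $0\le W\le G^c\mu_j+H_\infty\le V$. Put $A(t)=(1-(m-1)\Lambda^mt)^{-\alpha}$, so that $A\ge1$ and $A'=(\Lambda A)^m$. We claim that
$$w_j(t)\le A(t)\,W_{j,\Lambda}\qquad(t<\alpha\Lambda^{-m}). \tag{7}$$

If not, then for some $\delta>0$ and some compact time interval starting at $0$, the function $y=w_j-AW-\delta t$ has a positive maximum. It is attained at a point $(x_0,t_0)$ with $x_0\in\Omega_j$ and $t_0>0$. There $y_t\ge0$, so $u_j>\Lambda AW^{1/m}$. By continuity this persists near $x_0$ at time $t_0$. On that neighbourhood,
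$$\Delta y=u_j+(A-1)\mu_j-\Lambda AV^{-1/p}W\ge u_j-\Lambda AW^{1/m}>0.$$
This contradicts the strong maximum principle and proves (7).

**No concentration at $t=0$.** Let $0\le\zeta\in C_c^\infty(M)$. For large $j$,
$$\Lambda\int\zeta V^{-1/p}W=\int\zeta\mu_j+\int W\Delta\zeta\le C_\zeta.$$
Hence for every $k>0$,
$$\int\zeta W\le \frac{C_\zeta k^{1/p}}\Lambda+\int_{\{V>k\}}\zeta V.$$
So $W_{j,\Lambda}\to0$ in $L^1_{\rm loc}$ as $\Lambda\to\infty$, uniformly in $j$. By (7), $w_j(t)\to0$ in $L^1_{\rm loc}$ as $t\downarrow0$, uniformly in $j$.

**The limit.** By (7) with $\Lambda=\Lambda_0$, the $u_j$ are locally bounded in $L^m$. A subsequence converges locally uniformly on $M\times(0,\alpha\Lambda_0^{-m})$ to a solution $u$. By the previous step, $u_j^m\to u^m$ in $L^1_{\rm loc}$ up to $t=0$. Thus $\Delta w(t)=u(t)-\mu$, and $u$ has initial trace $\mu$.

Put $f_j=\int\eta u_j^m\,dt$. By (7) and Hölder's inequality, $|f_j|\le C_\eta V$ and $\int|\eta'|u_j\,dt\le C_\eta V^{1/m}$. Since $cV=\Lambda_0V^{1/m}$, identity (5) gives
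$$|(-\Delta+c)f_j|\le C_\eta(\mu_j+cV).$$
On $\partial\Omega_j$, the function $f_j$ equals the $c$-harmonic function $\int\eta\,dH^j_t$. Their difference in $\Omega_j$ is therefore at most $C_\eta G^c(\mu+cV)$ in absolute value. Letting $j\to\infty$ gives (6). ∎

**Proof of Theorem 2.** The upper bound is Lemma 5 with $t=0$. Conversely, let $V$ satisfy (4). Replacing $V$ by $V+1$ preserves (4). With $c=\lambda V^{-1/p}$ we then have $(-\Delta+c)V\ge\mu$, so $G^c\mu\le V$. Apply Proposition 6 with $H=0$. ∎

## 4. Linear estimates

In Sections 4–8, $M$ is pinched and $0\le c\le1$. Constants in $\lesssim$ and $\asymp$ depend only on $N,m,a,b$ unless indicated. **They are independent of $c$.** Put
$$g^c(y)=\langle G^c(\cdot,y)\rangle,\qquad K^c_y=G^c(\cdot,y)/g^c(y),\qquad \Gamma^c=\min(1,G^c).$$
We omit the superscript when $c=0$.

Harnack's inequality and the local Green function estimates give the following. We have $\langle G^c(\cdot,y)\rangle_x\asymp\Gamma^c(x,y)$, and $\Gamma^c$ changes by a bounded factor when either argument moves a bounded distance.

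We use Ancona's theorem [A1]; see also [KL] for the dependence of the constants. It applies uniformly to our operators, because $0\le c\le1$ and the bottom of the spectrum of $-\Delta$ is at least $(N-1)^2a^2/4$.

**Theorem (Ancona).** *If $d(z,[x,y])\le D$, then*
$$\Gamma^c(x,y)\asymp_D\Gamma^c(x,z)\,\Gamma^c(z,y). \tag{8}$$
*The kernel $K^c_y$ extends continuously to $y\in\partial M$. Every nonnegative $c$-harmonic function equals $K^c\sigma$ for a unique finite measure $\sigma$ on $\partial M$.*

By the spectral gap and interpolation for the heat semigroup, $G$ is bounded on $L^r$ for $1<r<\infty$. Applying it to $1_{B(x,1)}$ gives, for every $1$-separated set $Y$,
$$\sum_{z\in Y}\Gamma(x,z)^r\le C_r. \tag{9}$$

Let $x'$ be the point of $[o,y]$ nearest to $x$. Since triangles are thin, $x'$ is within a bounded distance of $[x,y']$ for every $y'\in[o,y]$. So if $d(z,x')\le1$, then (8) gives
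$$g^c(x)\asymp g^c(z)\,\Gamma^c(x,z),\qquad \langle K^c_y\rangle_x\asymp\frac{\Gamma^c(x,z)}{g^c(z)}. \tag{10}$$
For $y\in\partial M$ this follows by taking a limit along the ray. In particular,
$$K^c_y(x)\gtrsim\langle K_y^c\rangle_z\asymp\frac1{g^c(z)}\qquad(y\in O_z,\ x\in B(z,1)). \tag{11}$$

**Lemma 7.** *For every measure $\sigma$ on $\overline M$, we have $\int g\,(K\sigma)^{1/m}\lesssim\mathcal E(\sigma)$.*

*Proof.* Given $x$ and $y$, choose $z\in X$ within distance $1$ of $x'$. Then $y\in O_z$, and (10) yields
$$g(x)^m\langle K\sigma\rangle_x\lesssim\sum_{z\in X}g(z)^{m-1}\,\Gamma(x,z)^{m+1}\,\sigma(O_z).$$
By Jensen's inequality, the integral is at most a constant times $\sum_{x\in X}g(x)\langle K\sigma\rangle_x^{1/m}$. Use subadditivity of the $m$-th root, and sum over $x$ by (9) with $r=1+1/m$. ∎

For $y\in\overline M$ define
$$R^c_y=K_y-G^c(cK_y),\qquad S^c(y)=\langle R_y^c\rangle.$$
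The Feynman–Kac formula gives
$$R^c_y(x)=K_y(x)\,\mathbb E_x^y\Big[\exp\Big(-\int c(B_t)\,dt\Big)\Big].$$
Here $B$ is the Doob transform by $K_y$ of the diffusion generated by $\Delta$, and the integral runs over its lifetime. Thus $0\le S^c\le1$, and Jensen's inequality gives
$$R_y^{sc}\le(R_y^c)^sK_y^{1-s}\qquad(0<s<1). \tag{12}$$

**Lemma 8.**

**(a)** *$R_y^c=S^c(y)K_y^c$ for all $y\in\overline M$, and $S^c=g^c/g$ on $M$.*

**(b)** *If $y\in O_z$, then $S^c(y)\lesssim S^c(z)$. If also $x\in B(z,1)$ and $0<s<1$, then*
$$R^c_y(x)\gtrsim_s\frac1{g(z)}\Big(\frac{S^{sc}(y)}{S^{sc}(z)}\Big)^{1/s}.$$

**(c)** *If $\xi\in\partial M$ and $\int g^ccK^c_\xi<\infty$, then $\int gcK_\xi<\infty$ and $S^c(\xi)>0$.*

*Proof.* (a) For $y\in M$ this is the resolvent identity. For $\xi\in\partial M$, the function $R^c_\xi$ is $c$-harmonic, so it equals $K^c\tau$ for some $\tau$. By (11) and (10),
$$\tau(O_z)\lesssim g^c(z)\langle R_\xi^c\rangle_z\le g(z)\langle K_\xi\rangle_z\asymp\Gamma(z,z')^2,$$
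where $z'$ is the projection of $z$ on $[o,\xi]$.

Let $F\subset\partial M\setminus\{\xi\}$ be compact. If $O_z$ meets $F$, then $z'$ is within bounded distance of a ray from $o$ to $F$. So $z'$ stays in a bounded set, and $\tau(O_z\cap F)\le C_F\Gamma(z,o)^2$. This is summable over $z\in X$ by (9). Every boundary point lies in infinitely many of these shadows, so $\tau(F)=0$. Hence $\tau=S^c(\xi)\delta_\xi$.

(b) Average $S^c(y)K_y^c\le K_y$ over $B(z,1)$ and use (11). This gives the first claim. Averaging (12), with Hölder's inequality, gives
$$\frac{S^{sc}(y)}{g^{sc}(z)}\lesssim\langle R^c_y\rangle_z^s\,g(z)^{s-1}.$$
Together with (a) and (11), this gives the second claim.

(c) Let $z_i$, $i\ge0$, be the point of $[o,\xi]$ at distance $i$ from $o$. Put $e_i^c(x)=\langle G^c(\cdot,x)\rangle_{z_i}$.

Given $x$, choose $z_i$ within distance $1$ of its projection on the ray. By (10), $g^c(x)K^c_\xi(x)\asymp e_i^c(x)^2$. By (8), $e^c_j(x)\asymp e^c_i(x)\Gamma^c(z_i,z_j)$ for all $j$. So (9) gives
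$$g^cK^c_\xi\asymp\sum_j(e^c_j)^2,$$
and the same holds for $c=0$.

The resolvent identity reads $e_j^0=e_j^c+G(ce_j^c)$. Since $c\le1$, it implies
$$\|\sqrt c\,e_j^0\|_2\le(1+\|G\|_{2\to2})\,\|\sqrt c\,e_j^c\|_2.$$
Squaring and summing gives $\int gcK_\xi\lesssim\int g^ccK_\xi^c<\infty$.

If $S^c(\xi)=0$, then $K_\xi=G^c(cK_\xi)$ lies below the potential $G(cK_\xi)$. This contradicts (P1). ∎

## 5. The lateral trace

A *gauge for $\mu$* is a pair $(V,\lambda)$ satisfying (4) with $V\ge(2\lambda)^p$. To a gauge we attach the coefficient
$$c=2\lambda V^{-1/p}\le1.$$
Then $(-\Delta+c)V\ge\mu+\frac12cV$. Hence
$$G^c\big(\mu+\tfrac12cV\big)\le V,\qquad \int g^ccV=2\lambda\int g^cV^{1/m}<\infty. \tag{13}$$
The next lemma computes $\operatorname{Tr}$ in any gauge.

**Lemma 9.** *Let $(V,\lambda)$ be a gauge and let $0\le f\le AV$ for a constant $A$. Suppose $|f-K^c\sigma|$ lies below a $c$-potential, where $\sigma$ is a finite measure on $\partial M$. Then $\sigma$ is carried by the union of the sets*
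$$F_k=\Big\{\xi\in\partial M:\ S^c(\xi)\ge1/k,\ \int gcK_\xi\le k\Big\},$$
*and $\operatorname{Tr}f=\sigma/S^c$. Each measure $\beta_k=(\sigma/S^c)|_{F_k}$ satisfies (2).*

*Proof.* By (P1), $K^c\sigma\le AV$. So $\int g^ccK^c\sigma<\infty$ by (13). Lemma 8(c) shows that $\sigma$ is carried by $\bigcup F_k$.

*The measures $\beta_k$ have finite entropy.* By (11),
$$\beta_k(O_z)\lesssim kA\,g^c(z)V(x)\qquad(x\in B(z,\tfrac12)).$$
If $\beta_k(O_z)>0$, then $g(z)\lesssim k\,g^c(z)$ by Lemma 8(b). The balls $B(z,\frac12)$, $z\in X$, are disjoint. Therefore
$$\mathcal E(\beta_k)\lesssim kA^{1/m}\int g^cV^{1/m}<\infty.$$

*They satisfy the inequality in (2).* By Lemma 8(a),
$$K\beta_k=K^c(\sigma|_{F_k})+G^c(cK\beta_k)\le f+Q$$
for some $c$-potential $Q$. Since $f\ge0$, we may replace $Q$ by $\min(Q,K\beta_k)$, which is a $c$-potential by (P2). Then $\int gcQ\le k\|\beta_k\|$, and (P3) applies. Hence $\operatorname{Tr}f\ge\sigma/S^c$.

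*The reverse inequality.* Let $\beta$ satisfy (2), with potential $P$. Then
$$K^c(S^c\beta)\le K\beta\le K^c\sigma+(\text{a $c$-potential}).$$
By (P1) and uniqueness of the Martin representation, $S^c\beta\le\sigma$.

It remains to show that $\beta'=\beta|_{\{S^c=0\}}$ vanishes. The harmonic function $h=K\beta'$ equals $G^c(ch)$. So $Y=\min(h,AV)$ is a $c$-potential. Moreover,
$$cY\le2\lambda V^{-1/p}h^{1/m}(AV)^{1/p}=2\lambda A^{1/p}h^{1/m}.$$
By Lemma 7 and (P3), $Y$ lies below a potential. Since $h\le AV+P$, we have $h\le Y+P$. So $h=0$ by (P1). ∎

By the Riesz decomposition, the lemma applies to $f=V$. Thus $\operatorname{Tr}V$ is tame, and the $c$-harmonic part of $V$ is $K^c(S^c\operatorname{Tr}V)$.

**Construction of $\nu$.** Let $u$ be a solution with initial trace $\mu$; Section 8 shows that every solution has one. Fix $t_*<T$. Adding a constant to the function in Lemma 5 gives a gauge with $V\ge w(t_*)$.

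Let $\eta$ be supported in $[0,t_*)$. By (5) and Hölder's inequality, the signed measure $\tau_\eta=(-\Delta+c)f_\eta$ satisfies $|\tau_\eta|\le C_\eta(\mu+cV)$. By (13), $G^c|\tau_\eta|$ is a $c$-potential.

The function $f_\eta-G^c\tau_\eta$ is $c$-harmonic and linear in $\eta$. For $\eta\ge0$ it is nonnegative by (P1), so it equals $K^c\sigma_\eta$ for a measure $\sigma_\eta$. Lemma 9 gives
$$|f_\eta-K^c\sigma_\eta|\le\text{a $c$-potential},\qquad \operatorname{Tr}f_\eta=\sigma_\eta/S^c. \tag{14}$$

The map $\eta\mapsto\sigma_\eta$ is positive and linear. So there is a Radon measure $\Sigma$ on $\partial M\times[0,t_*)$ with $\sigma_\eta=\int\eta\,\Sigma(\cdot,dt)$. Then $\nu=\Sigma/S^c$ satisfies (3) on $[0,t_*)$.

The measures $\operatorname{Tr}f_\eta$ are $\sigma$-finite and do not depend on the gauge. Hence (3) determines $\nu$ uniquely, and the constructions for different $t_*$ agree.

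## 6. Uniqueness: proof of Theorem 1(b)

Let $u_1,u_2$ have the same pair $(\mu,\nu)$, and fix $t_*<T$. Add the two functions given by Lemma 5, double $\lambda$, and add a constant. This gives a common gauge with $V\ge w_1(t_*)+w_2(t_*)$. By (3) and (14), $|f_{1,\eta}-f_{2,\eta}|$ lies below a $c$-potential for every $\eta\ge0$ supported in $[0,t_*)$.

Choose $\theta>1$ and $\delta,t_1>0$ with $\theta t_1+\delta<t_*$. For $0<t\le t_1$ put
$$z(t)=w_1(t)-w_2(\theta t+\delta),\qquad \tilde u_2(t)=u_2(\theta t+\delta).$$
The initial traces cancel, so
$$\Delta z=u_1-\tilde u_2,\qquad z_t=u_1^m-\theta\tilde u_2^m,\qquad z\le V.$$
In particular, $z$ is continuous for $t>0$.

As $t\downarrow0$, we have $z_+(t)\le w_1(t)\to0$ in $L^1_{\rm loc}$. Also $\Delta z\ge-\tilde u_2$, which is locally bounded below uniformly in $t$. The mean value inequality on small balls then shows that $z_+(t)\to0$ locally uniformly.

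Choose $L$ with $(1-\theta^{-1/m})L^{1/m}>2\lambda$. By the above, the function
$$Z(x)=\sup_{0<t\le t_1}e^{-Lt}z_+(x,t)$$
is continuous, and the supremum is attained wherever $Z>0$.

**$Z$ lies below a $c$-potential.** Choose finitely many cutoffs $\eta_i$, supported in $[0,t_*)$, such that for each $t\le t_1$ one of them satisfies $1_{[0,t]}\le\eta_i\le1_{[0,t+\delta]}$. For that index, $z(t)\le f_{1,\eta_i}-f_{2,\eta_i}$. Hence
$$Z\le\sum_i|f_{1,\eta_i}-f_{2,\eta_i}|.$$

**$Z$ is $c$-subharmonic.** Let $H\ge0$ be $c$-harmonic in a ball, with boundary values $Z$. Suppose $Z-H$ has a positive maximum at $x_0$, and let $t_0$ attain $Z(x_0)$.

At $(x_0,t_0)$ we have $z_t\ge Lz$, that is,
$$u_1^m\ge\theta\tilde u_2^m+Lz.$$
Thus $\tilde u_2\le\theta^{-1/m}u_1$ and $u_1\ge(Lz)^{1/m}$. It follows that
$$\Delta z=u_1-\tilde u_2>2\lambda z^{1/m}.$$
By continuity this holds near $x_0$ at time $t_0$. Since $z\le V$, we also have $2\lambda z^{1/m}\ge cz$ there.

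So $\varphi=e^{-Lt_0}z(\cdot,t_0)$ satisfies $\Delta(\varphi-H)>c(\varphi-H)\ge0$ near $x_0$. But $\varphi-H$ has a maximum at $x_0$, which is impossible. Therefore $Z\le H$.

By (P1), $Z=0$. Thus $w_1(t)\le w_2(\theta t+\delta)$. Let $\delta\downarrow0$ and $\theta\downarrow1$, and then exchange the two solutions. We get $w_1=w_2$, and hence $u_1=u_2$. ∎

## 7. The entropy criterion

**Proposition 10.** *Let $\mu$ be a Radon measure on $M$, let $\beta$ be a Borel measure on $\partial M$, and put $\pi=g\mu+\beta$. There is $C=C(N,m,a,b)$ such that:*

**(i)** *If $(V,\lambda)$ is a gauge for $\mu$ with $\operatorname{Tr}V\ge\beta$, then $\ell(\pi)\le C\lambda$.*

**(ii)** *If $\ell(\pi)<l<\infty$, there is such a gauge with $\lambda\le Cl$.*

*Proof of (i).* By Lemma 9, $\pi$ is tame, with $E_k=B(o,k)\cup F_k$. Let $\sigma\le\pi|_{E_k}$ and $h=K\sigma$. The interior part of $\sigma$ contributes a potential to $h$, and its boundary part satisfies (2) with $f=V$. So $(h-V)_+$ lies below a potential.

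Since $-\Delta h\le\mu$, we have $\Delta(h-V)\ge-\lambda V^{1/m}$. Kato's inequality gives $\Delta(h-V)_+\ge-\lambda h^{1/m}$. By Lemma 7, $G(h^{1/m})$ is a potential, so (P1) yields
$$h\le V+\lambda G(h^{1/m}).$$
Average over $B(o,1)$ and use Lemma 7 again:
$$\|\sigma\|\le\langle V\rangle+C\lambda\,\mathcal E(\sigma).$$
Letting $k\to\infty$ extends this to all $\sigma\le\pi$.

*Proof of (ii).* Let $E_k$ be as in the definition of tameness, and assume (1). Put
$$\pi^k=\pi|_{E_k},\qquad h_k=K\pi^k,\qquad J(v)=\min(v,\lambda v^{1/m}),$$
with $\lambda$ to be chosen. The function $J$ is nondecreasing and $1$-Lipschitz on $[0,\infty)$.

**Step 1: truncated problems.** By Lemma 7, $Q=G(J(h_k))$ is a potential. Let $G^1$ be the Green operator of $-\Delta+1$. The map
$$P\mapsto G^1\big(P+J(h_k-P)\big)$$
preserves order. It also preserves the set $\{0\le P\le\min(h_k,Q)\}$, because $G^1h_k\le h_k$ and $G^1(Q+J(h_k))=Q$.

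Iterating from $0$ gives a fixed point $P_k$. It satisfies $-\Delta P_k=J(h_k-P_k)$ and is a potential by (P2). Thus $U_k=h_k-P_k\ge0$ solves
$$-\Delta U_k+J(U_k)=\mu|_{E_k}.$$
By Kato's inequality, $(U_k-U_{k+1})_+$ is subharmonic. It lies below $P_{k+1}$, so $U_k\le U_{k+1}$.

**Step 2: a uniform bound.** Fix $k$ and drop it from $U_k,P_k,h_k$. In this step put
$$c=\min(1,\lambda U^{-1/p}),\qquad s=\tfrac12\big(1+\tfrac1m\big),\qquad S=S^{sc}.$$
Then $J(U)=cU$, so
$$(-\Delta+c)P=ch,\qquad(-\Delta+sc)P=sc\,h+(1-s)cU.$$
By (P2), $P$ is both a $c$-potential and an $sc$-potential. Hence
$$U=\int R^c_y\,d\pi^k(y),\qquad U+(1-s)G^{sc}(cU)=\int R_y^{sc}\,d\pi^k(y). \tag{15}$$

Put $I=\int g^{sc}cU$. Averaging the second identity over $B(o,1)$ shows that $I<\infty$. Applying (1) to the level sets of $S$, we obtain
$$\langle U\rangle+(1-s)I=\int_0^1\pi^k(\{S>r\})\,dr\le C_0+l\int_0^1\mathcal E\big(\pi^k|_{\{S>r\}}\big)\,dr. \tag{16}$$

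Let $z\in X$ and $x\in B(z,\frac12)$. The first identity in (15) and Lemma 8(b) give
$$\pi^k\big(O_z\cap\{S>r\}\big)\lesssim g(z)\,U(x)\,\big(S(z)/r\big)^{1/s}.$$
By Lemma 8(b) again, the left side vanishes for $r\ge CS(z)$. Since $sm>1$, it follows that
$$\int_0^1g(z)^{1/p}\,\pi^k\big(O_z\cap\{S>r\}\big)^{1/m}dr\lesssim g(z)S(z)\,U(x)^{1/m}=g^{sc}(z)\,U(x)^{1/m}.$$
Average over $x$ and sum over $z$. The last integral in (16) is then at most $C_1\int g^{sc}U^{1/m}$, with $C_1=C_1(N,m,a,b)$.

Where $c<1$ we have $U^{1/m}=cU/\lambda$. Where $c=1$ we have $U^{1/m}\le\lambda^\alpha$. Also $s\int g^{sc}c=\langle G^{sc}(sc)\rangle\le1$. Therefore
$$\langle U\rangle+(1-s)I\le C_0+C_1l\Big(\frac I\lambda+\frac{\lambda^\alpha}s\Big).$$
Choose $\lambda=C_1l/(1-s)$. The terms containing $I$ cancel, so $\sup_k\langle U_k\rangle<\infty$.

**Step 3: the limit.** The $U_k$ form an increasing sequence of nonnegative supersolutions of $-\Delta+1$, with bounded means. Their limit $U_\infty$ is therefore locally integrable, and $-\Delta U_\infty+J(U_\infty)=\mu$. So $V=U_\infty+(2\lambda)^p$ defines a gauge for $\mu$. Finally,
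$$K(\beta|_{E_k})\le h_k\le V+P_k,$$
which gives $\operatorname{Tr}V\ge\beta$. ∎

## 8. Completion of the proof of Theorem 1

**Part (c), for solutions with an initial trace.** Take $\eta$ and $\lambda$ from Lemma 5, and let $V=f_\eta+(2\lambda)^p$. By (3),
$$\operatorname{Tr}V\ge\operatorname{Tr}f_\eta\ge\nu(\cdot\times[0,t]).$$
Proposition 10(i) gives $\ell(\pi_t)\lesssim(T'-t)^{-1/m}$. Let $T'\uparrow T$.

**Part (d).** Fix $0<t<T$. Proposition 10(ii) gives a gauge for $\mu$ with
$$\operatorname{Tr}V\ge\nu(\cdot\times[0,t]),\qquad \lambda\le2C(C_*t)^{-1/m}.$$
If $C_*$ is large enough, then $\alpha(2\lambda)^{-m}\ge t$. Put $H_r=0$ for $r<0$, and
$$H_r=K^c\big(S^c\,\nu(\cdot\times[0,\min(r,t)])\big)\qquad(r\ge0).$$
The $c$-harmonic part of $V$ is $K^c(S^c\operatorname{Tr}V)$, so $G^c\mu+H_\infty\le V$.

Proposition 6, with $\Lambda_0=2\lambda$, gives a solution on $(0,t)$ with initial trace $\mu$. The measure $\nu(\cdot\times[0,t])$ is carried by $\{S^c>0\}$, because $\operatorname{Tr}V$ is. So (6), (13) and Lemma 9 show that the lateral trace of this solution is $\nu$ on $[0,t)$. By part (b), the solutions for different $t$ agree. Together they define a solution on $(0,T)$.

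**Existence of the initial trace.** Let $u$ be any solution. We may assume $T<\infty$. If $w(t)\in L^1_{\rm loc}$, then
$$u(s)=u(t)-\Delta\int_s^tu^m$$
converges in distributions as $s\downarrow0$. By positivity it converges vaguely to a Radon measure, and we are done.

Suppose instead that $w(t)\notin L^1_{\rm loc}$ for one, and hence every, $t\in(0,T)$. For a ball $\Omega$ with Dirichlet Green operator $G_\Omega$, put
$$\Phi(s)=G_\Omega u(t)+\int_s^tu^m\qquad(0<s\le t).$$
Then $-\Delta\Phi=u$ and $\Phi_s=-u^m$. The superharmonic functions $\Phi(s)$ increase as $s\downarrow0$, so their limit is either locally integrable or identically infinite. Taking $\Omega$ large, we see that $\int_s^tu^m\to\infty$ everywhere. By Dini's theorem, the convergence is locally uniform.

*A lower bound.* Let $r=\sqrt{1+\rho^2}$, which satisfies $\Delta r\le C$. Take $\Omega=\{r<R\}$ and $\psi=\kappa(R-r)^p$. For small $\kappa>0$, independent of $R$,
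$$-\Delta\psi\le C\kappa p(R-r)^\alpha<(\alpha\psi)^{1/m}\quad\text{in }\Omega.$$

We claim that $\Psi=(s+\varepsilon)^{-\alpha}\psi$ lies below $\Phi$ for every $\varepsilon>0$. This holds on $\partial\Omega$ and for small $s$. At a positive maximum of $\Psi-\Phi$ we would have $\Psi_s\ge\Phi_s$, and so
$$u\ge(s+\varepsilon)^{-\alpha}(\alpha\psi)^{1/m}>-\Delta\Psi.$$
Then $\Delta(\Psi-\Phi)>0$ nearby, which is impossible. This proves the claim.

Taking $s=t$ and $\varepsilon\downarrow0$ gives $G_\Omega u(t)\ge t^{-\alpha}\psi$. Let $\sigma_R$ be the measure with density $g\,u(t)1_{B(o,R)}$. Averaging over $B(o,1)$, we find
$$\|\sigma_R\|\ge\kappa\,t^{-\alpha}(R-2)^p\qquad(R>2). \tag{17}$$

*An upper bound.* We have $\Delta\rho\ge q:=(N-1)a$. Let $v$ be the radial function with $v(\infty)=0$ and $v'=-q^{-1}\min(1,e^{-q(\rho-R)})$. It satisfies $-\Delta v\ge1_{B(o,R)}$. Hence $\int_{B(o,R)}g\lesssim R$.

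Each point of $B(o,R)$ lies in at most $CR$ shadows $O_z$, $z\in X$, all with $\rho(z)\le R+1$. Hölder's inequality therefore gives
$$\mathcal E(\sigma_R)\lesssim R\,\|\sigma_R\|^{1/m}.$$
The solution $u(\cdot+t)$ has initial trace $u(t)$. So part (c) gives $\ell(g\,u(t))\lesssim(T-t)^{-1/m}$. Inserting $\sigma_R$ in (1), we obtain
$$\limsup_{R\to\infty}R^{-p}\|\sigma_R\|\lesssim(T-t)^{-\alpha}.$$
For small $t$ this contradicts (17). Theorem 1 is proved. ∎

## 9. Growth classes

**Proof of Theorem 3(a).** The gauges given by Lemma 5 satisfy $V\le C\omega(\rho)^p$ outside a ball. So $c\ge\varepsilon/\omega(\rho)$ there, for some $\varepsilon>0$. By (11), $gK_\xi\gtrsim1$ on unit balls centred on $[o,\xi]$. Hence $\int gcK_\xi=\infty$ for every $\xi$. The sets $F_k$ of Lemma 9 are all empty, so $\nu=0$. Now apply Theorem 1(b). ∎

**Proof of Theorem 3(b).** Put $n=N-1$. In the ball model,
$$K_\xi(x)=\Big(\frac{1-|x|^2}{|x-\xi|^2}\Big)^n,$$
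and $O_z\cap\partial M$ is a cap of radius comparable to $1-|z|$.

Set $d_0=1$. Put $d_k=2^nd_{k-1}$ if this number is at most $\omega(k/2)^p$, and $d_k=d_{k-1}$ otherwise. Then $d_k\le\omega(k/2)^p$. Moreover $\sum d_k^{-1/p}<\infty$: indices of the first kind contribute a geometric series, and the others satisfy $d_k>2^{-n}\omega(k/2)^p$.

Construct a Cantor set in a bi-Lipschitz copy of $[0,1]^n$ in the sphere. At step $k$, keep one dyadic child of each retained cube if $d_k>d_{k-1}$, and keep all children otherwise. Generation $k$ then has $2^{nk}/d_k$ cubes. Let $\beta$ give each of them mass $2^{-nk}d_k$. Then
$$\mathcal E(\beta)\lesssim\sum_k\frac{2^{nk}}{d_k}\,2^{-nk/p}\,(2^{-nk}d_k)^{1/m}=\sum_kd_k^{-1/p}<\infty.$$
If $2^{-k-1}<1-|x|\le2^{-k}$, summing over dyadic annuli gives
$$K\beta(x)\lesssim\sum_{i\le k}2^{-n(k-i)}d_i\lesssim d_k\le\omega(\rho(x))^p.$$
Multiply $\beta$ by a small constant so that $h=K\beta\le\omega(\rho)^p$.

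Let $u_R$ solve the equation on $B(o,R)$ with zero initial data and $u_R^m=h$ on the boundary. Comparison with the stationary solution $h^{1/m}$ gives $u_R\le h^{1/m}$. Consequently
$$\int_0^tu_R^m=th-G_{B(o,R)}u_R(t)\ge th-G(h^{1/m}).$$
A subsequence converges to a solution $u$ with zero initial trace and $u^{m-1}\le h^{1/p}\le\omega(\rho)$. It satisfies $w(t)\ge th-G(h^{1/m})$. By Lemma 7, $G(h^{1/m})$ is a potential. So (P1) shows that $w(t)\not\equiv0$ for every $t>0$. ∎

**Proof of Theorem 4.** Put $\Phi=\log(4+\rho^2)$. Laplacian comparison gives $\Delta\rho\le C(1+\rho^2)/\rho$ [MP, Lemma 2.1]. Hence $\Delta\Phi^{p+1}\le C_1\Phi^p$.

Let $u,v$ be two solutions in the stated class with the same initial datum, and work on a compact time interval starting at $0$. The function $z=\int_0^t(u^m-v^m)$ satisfies $\Delta z=u-v$. So for some constant $A$,
$$|z|\le A\Phi^p,\qquad z_t\le A\Phi\,(\Delta z)_+.$$
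Extend $z$ by zero to $t<0$, and mollify in time with a kernel supported in $(0,\varepsilon)$.

The positive part is convex, so the second inequality cannot simply be averaged. We use instead the following consequence of it. Put $L=AC_1+1$ and, for $\delta>0$,
$$y=z-\delta e^{Lt}\Phi^{p+1}.$$
Almost everywhere on $\{y_t>0\}$ we have
$$\Delta z\ge\frac{z_t}{A\Phi}>\frac LA\,\delta e^{Lt}\Phi^p,$$
and hence $\Delta y>0$. Also $y<0$ at $t=0$ and outside a fixed ball $B$.

Since $z_t$ and $\Delta z$ are locally bounded, $y$ is continuous and belongs to $W^{2,1}_{r,\rm loc}$ for every finite $r$. Suppose $y$ is positive somewhere. Then for small $\gamma>0$, the function $y-\gamma t$ has a positive maximum at a point with $x\in B$ and $t>0$.

We apply Bony's maximum principle in its parabolic form [Ts]. If a function $\varphi\in W^{2,1}_{N+1,\rm loc}$ has a local maximum with respect to space and past times, then for every $\epsilon>0$ the set where $\varphi_t\ge-\epsilon$ and $\Delta\varphi\le\epsilon$ has positive measure in each backward neighbourhood of that point.

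Take $\varphi=y-\gamma t$ and $\epsilon<\min(\gamma,\delta/A)$. On the resulting set, $y_t>0$. So almost everywhere on it,
$$\Delta y>\Big(\frac LA-C_1\Big)\delta e^{Lt}\Phi^p\ge\frac\delta A>\epsilon,$$
a contradiction. This argument applies to $z$ itself, so the mollification is not needed. Thus $y\le0$. Let $\delta\downarrow0$ and exchange $u$ and $v$. We obtain $z=0$, and so $u=v$. ∎
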